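\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\co}{{\cal O}}
\newcommand{\wn}{{\cal W}^{k-1}_{n,d}}
\newcommand{\wnt}{\widetilde{\cal W}^{k-1}_{n,d}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\epf}{\hfill$\diamondsuit$}
\newcommand{\hd}[1]{\bigskip\noindent{\bf #1}\ }
\renewcommand{\thesection}{\S\arabic{section}}

\title{GEOGRAPHY OF BRILL-NOETHER LOCI BEYOND SMALL SLOPES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a non-singular complex projective curve of genus $g\ge13$, and let $\wn$ be the locus of stable bundles on $X$ of rank $n$ and degree $d$ with at least $k>n$ sections. Suppose that $2+\frac8{g-9}\le\frac dn\le g-1$ and that the expected dimension $\rho$ of $\wn$ is at least $2$. We prove that, for generic $X$, $\wn$ has a generically smooth component of dimension $\rho$, provided that finitely many explicit linear inequalities hold. These inequalities affect only a small set of slopes, and they can be dropped if $\rho>n^2$. We also obtain semistable bundles on every curve; in rank $2$ this requires no inequality other than $\rho\ge1$.
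\end{abstract}

\section*{Introduction}

A curve carries a line bundle with given degree and number of sections whenever a count of parameters says that it should. For bundles of higher rank this is false, and a central problem of Brill-Noether geography is to find out how much of it survives.

Let $X$ be a non-singular complex projective curve of genus $g$. We write $\wn$ for the locus of stable bundles of rank $n$ and degree $d$ on $X$ with at least $k$ independent sections, and $\wnt$ for its semistable analogue. The expected dimension of $\wn$ is the {\it Brill-Noether number}
$$\rho=n^2(g-1)+1-k(k-d+n(g-1)).$$
The triple $(n,d,k)$ is plotted on a map with coordinates $\lambda=k/n$, $\mu=d/n$, where the equation $\rho=1$ defines the {\it Brill-Noether curve}. By Serre duality one may assume $\mu\le g-1$.

Brambila-Paz, Grzegorczyk and Newstead [BGN] described these loci for $\mu\le1$. They proved that, for $0<\mu\le1$, $\wnt$ is non-empty exactly when
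$$g(k-n)+n\le d,$$
and that $\wn$, if non-empty, is irreducible and generically smooth of dimension $\rho$. Mercat [M1, M2] settled non-emptiness up to $\mu=2$. For larger slopes the difficulty lies in the case $k>n$ (see [BMNO]). Here the basic existence theorem is that of Teixidor [Te] (see also [M3, HHN]). Its parallelograms have integral vertices, so for fixed non-integral $\lambda$ it needs $\rho$ to be of the order of $gn^2$. Further cases are given in [BMNO, Z, BN1]. The case $k=n+1$ is completed in [BN2], using work of Farkas and Larson.

In this paper we reach the Brill-Noether curve itself, in every rank and along most of its length. We work in the range
\begin{equation}\label{range}
g\ge13,\qquad k>n\ge2,\qquad 2+\frac8{g-9}\le\mu\le g-1,
\end{equation}
and consider the following condition.

\medskip
\noindent$(*)$\quad{\it The inequality $r(k-n)+sn\le cd$ holds for all positive integers $r,s,c$ with}
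$$rs=c^2(g-1)+1,\qquad r(k-n)\ge ck,\qquad sn\ge ck.$$

\noindent The inequality of [BGN] has the same form, with $(r,s,c)=(g,1,1)$. When $\rho\ge1$, only the finitely many triples with $ck\le n(k-n)$ need be tested. Our results are as follows.

\bigskip
{\bf THEOREM A :} {\it Suppose that {\rm(\ref{range})} and $(*)$ hold, and that either $\rho\ge2$, or $\rho=1$ and $\gcd(n,d,k)=1$. Then, for generic $X$, $\wn$ has a component of dimension $\rho$ whose general member has exactly $k$ sections and injective Petri map.}

\bigskip
{\bf THEOREM $\tilde{\rm\bf A}$ :} {\it Suppose that {\rm(\ref{range})} and $(*)$ hold and that $\rho\ge1$. Then $\wnt$ is non-empty for every $X$.}

\bigskip
{\bf THEOREM B :} {\it In the range {\rm(\ref{range})}, the conclusions of both theorems hold without the assumption $(*)$ if}
$$\rho>\min\{n^2,\ (n-1)(k-n-1)\}.$$

{\bf THEOREM C :} {\it Let $g\ge13$, $n=2$, $k\ge3$ and $d\le2g-2$. If $\rho\ge1$, then $\widetilde{\cal W}^{k-1}_{2,d}$ is non-empty for every $X$. If $\rho\ge2$, then ${\cal W}^{k-1}_{2,d}$ is non-empty for generic $X$.}

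\bigskip
Condition $(*)$ removes from the map a family of small regions attached to the Brill-Noether curve, much as exceptional bundles do on ${\mathbb P}^2$ [DL]. Their slopes form a set of measure $O(g^\varepsilon)$ for every $\varepsilon>0$, in an interval of length about $g$ (see 2.2). The condition also holds automatically if $\rho\ge1$, $\gcd(n,k)=1$ and $k\le g-2$. For example, ${\cal W}^6_{3,28}$ has a component of dimension $4$ on a generic curve of genus $13$.

The statement one would like is that $\rho\ge0$ alone makes $\wnt$ non-empty throughout the range (\ref{range}). We do not prove this. The case $\rho=0$, and the triples with $\rho\le n^2$ which violate $(*)$, are left undecided, apart from those in Theorem C. We do not claim that $(*)$ is necessary, nor that $\wn$ is irreducible.

We construct our bundles by restricting a rigid bundle $F$ from a K3 surface. The use of K3 surfaces in Brill-Noether theory goes back to Lazarsfeld [La] and Mukai; for higher rank see [FO, Fe, FNO]. We borrow two wall-crossing arguments: the wall defined by the structure sheaf, as in Bayer [Ba], and Feyzbakhsh's method for proving stability of a restriction [Fe]. The main point here is the choice of Picard lattice. We make $c_1(F)$ independent of the class of the curve, which leaves very few ways of destabilising $F$. We also include a rational curve disjoint from $X$, which removes the last element from the kernel of the Petri map.

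In \S1 we fix notation, and \S2 contains the numerical part of the argument. The surface and its bundles are introduced in \S3. In \S4 we prove the vanishing theorem which controls the Petri map, and in \S5 we study sections and restriction. Theorems A, $\tilde{\rm A}$ and B are proved in \S6, and Theorem C in \S7.

\section{Notation and definitions}

We put $h=g-1$ and $m=k-n$, so that
\begin{equation}\label{rho}
\rho-1=k(d-k)-hnm=n^2\bigl(h-\lambda(\lambda-\mu+h)\bigr).
\end{equation}
In \S\S1--6 we assume (\ref{range}) and $\rho\ge1$. In particular $h\ge12$ and $\lambda^2\le h$.

\hd{1.1.}{\it Mukai vectors.} The Mukai vector, or {\it class}, of a sheaf on a K3 surface is $(r,B,s)=(\rk,c_1,{\rm ch}_2+\rk)$. We write
$$\langle(r,B,s),(r',B',s')\rangle=B\cdot B'-rs'-r's$$
and $\chi(w,w')=-\langle w,w'\rangle$; the latter is the Euler form. The class $w$ of a simple sheaf satisfies $w^2\ge-2$.

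\hd{1.2.}{\it Petri map.} For a bundle $E$ on $X$, this is the multiplication map
$$H^0(E)\otimes H^0(E^*\otimes K)\to H^0(E\otimes E^*\otimes K).$$
The following standard lemma reduces our theorems to the construction of one example.

\hd{Lemma 1.3.}{\it Suppose that some curve of genus $g$ carries a stable bundle $E$ of rank $n$ and degree $d$ with $h^0(E)\ge k$ and injective Petri map. Then the conclusions of Theorems {\rm A} and $\tilde{\rm A}$ hold for $(n,d,k)$.}

{\it Proof:} Let $T$ be the deformation space of the curve and $N$ that of the curve together with $E$; the map $N\to T$ is smooth. The cohomology of the bundles parametrised by $N$ is computed by an $h^1(E)\times h^0(E)$ matrix of functions which vanishes at the origin. Its derivative along the fibre of $N\to T$ is dual to the Petri map. Hence the map from $N$ to the product of $T$ with the space of matrices is smooth near the origin.

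Since $h^1(E)\ge h^0(E)$, there are arbitrarily small matrices with kernel of dimension $k$. So every nearby curve carries a stable bundle with exactly $k$ sections and injective Petri map, and $\wn$ is smooth of dimension $\rho$ at such a bundle. The assertion for every curve follows from semistable reduction for bundles and semicontinuity of $h^0$.\epf

\section{The geography of condition $(*)$}

In this section we examine how often $(*)$ fails, and then put the hypotheses of our theorems into the form in which they will be used.

\hd{2.1.}{\it An identity.} If $rs=hc^2+1$, then (\ref{rho}) gives
\begin{equation}\label{id}
(rm-ck)(sn-ck)+ck(rm+sn-cd)=nm-c^2(\rho-1).
\end{equation}
Suppose that $(r,s,c)$ violates $(*)$. Then
\begin{equation}\label{viol}
ck+c^2(\rho-1)\le nm,\qquad\mbox{so}\qquad\rho\le(n-1)(m-1).
\end{equation}
If $rm-ck$ and $sn-ck$ are both positive, their product is at least their sum minus $1$, hence at least $c(d-2k)$. In this case (\ref{id}) gives
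\begin{equation}\label{both}
d-k\le nm,
\end{equation}
and so $k\ge h$ by (\ref{rho}). If one of them is zero and $\gcd(n,k)=1$, then $m$ or $n$ divides $c$, contrary to (\ref{viol}). Thus $(*)$ holds when $\gcd(n,k)=1$ and $k\le g-2$.

\hd{2.2.}{\it The excluded slopes.} This paragraph is not used in the proofs. Let $(r,s,c)$ violate $(*)$, and put $t=m/k$, $\alpha=rt-c\ge0$, $\beta=s(1-t)-c\ge0$. By (\ref{rho}) and (\ref{id}),
$$0\le\mu-(\lambda+ht)<1/c^2,\qquad\alpha\beta<t(1-t),\qquad\alpha+\beta>c\,(ht(1-t)-1).$$
If $ht(1-t)<2$, then $\lambda<2$ and $\mu<7$. Otherwise $\min\{\alpha,\beta\}<4/(ch)$. As $r,s>c$, this confines $t$ to two intervals of length $4/(c^2h)$. The derivative of $\lambda+ht$ with respect to $t$ is at most $2h$, so $\mu$ is confined to two intervals of length $9/c^2$. The number of divisors of $hc^2+1$ is $O((hc^2)^\varepsilon)$. Summing over $c$, we find that the excluded slopes have measure $O(g^\varepsilon)$.

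\bigskip
From now on we put
$$\kappa=\frac{h-6}{2(h-3)}\,d.$$

\hd{Lemma 2.3.}{\it We have $k\le\kappa$; in particular $d>2k$.}

{\it Proof:} Let $\theta=\kappa/d$. The function $\lambda(\lambda-\mu+h)$ increases with $\lambda>0$, so by (\ref{rho}) it suffices to show that $\theta\mu(\theta\mu-\mu+h)\ge h$. The left side is concave in $\mu$, so we check the two ends of the range (\ref{range}). For $\mu=h$ we need $\theta^2h\ge1$. For $\mu=2(h-4)/(h-8)$ we need $3h^2-40h+96\ge0$. Both hold for $h\ge12$.\epf

\hd{2.4.}{\it Holes and semicircles.} We write points of the upper half-plane as $t+iy$. A {\it hole} is a point
$$\frac cr+\frac i{r\sqrt h},\qquad\mbox{where }r,s,c\in{\mathbb Z},\quad r>0,\quad rs=hc^2+1.$$
Since $\gcd(r,c)=1$, a hole is determined by its real part. The set of holes is discrete, and is invariant under $t\mapsto-t$ and $t\mapsto t+1$. Put
$$f(t)=t^2-\frac d{hn}t+\frac m{hn},\qquad f^*(t)=t^2-\frac d{hm}t+\frac n{hm},\qquad f_1(t)=f^*(1-t).$$
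We have $d^2-4hnm=(d-2k)^2+4(\rho-1)>0$. So $f(t)+y^2=0$ defines a semicircle $\gamma$, with centre $t_0=d/(2hn)$ and radius $\tau<t_0\le\frac12$. In the same way $f^*$ and $f_1$ define semicircles $\gamma^*$ and $\gamma_1$, the latter with centre $t_1=1-d/(2hm)$. The words ``inside'' and ``outside'' are always meant strictly. At a hole,
$$f(t)+y^2=\frac{rm+sn-cd}{hnr},$$
so the hole is outside $\gamma$ if and only if $rm+sn>cd$. The number $t_*=m/k=(nt_0+mt_1)/k$ lies between $t_0$ and $t_1$, and
\begin{equation}\label{tstar}
f(t_*)=-\frac{m(\rho-1)}{hnk^2},\qquad f_1(t_*)=-\frac{n(\rho-1)}{hmk^2},
\end{equation}
\begin{equation}\label{sum}
nf(t)+mf_1(t)=k(t-t_*)^2-\frac{\rho-1}{hk}.
\end{equation}

We shall need three conditions.

\noindent(C1) {\it Every hole with $c>0$ which is outside $\gamma$ has $\min\{rm,sn\}<c\kappa$.}

\noindent(C2) {\it No hole with $t_0\le t\le t_1$ is outside both $\gamma$ and $\gamma_1$.}

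\noindent(C3) $\lambda-1+\mu(h-\mu)/(2h)>1$.

\noindent Conditions (C1) and (C2) are unchanged if $n$ and $m$ are interchanged. For (C1) one also interchanges $r$ and $s$, and for (C2) one applies $t\mapsto1-t$.

\hd{Lemma 2.5.}{\it Assume {\rm(C1)}. A hole $t+iy$ with $t>0$ which is outside $\gamma$ is of one of the following types.

{\rm(i)} $sn<c\kappa$, $t<t_0$, and the hole is inside the semicircle orthogonal to $\gamma$ which ends at $0$.

{\rm(ii)} $rm<c\kappa$ and $t>t_0$.

\noindent The same holds for $\gamma^*$, with $n$ and $m$ interchanged. For $\gamma$, a hole of type {\rm(ii)} with $t<1$ is moreover inside the semicircle orthogonal to $\gamma$ which ends at $1$.}

{\it Proof:} If $rm<c\kappa$, then $sn>c(d-\kappa)$. Since $s\le(h+1)ct$, we get
\begin{equation}\label{gap}
t>\frac{h^2}{(h+1)(h-3)}\,t_0,\qquad\mbox{and so}\qquad t-t_0>\frac{2t}{h-1}.
\end{equation}
If $sn<c\kappa$, the symmetric argument gives $c/s>d/(2hm)$. Since $t^2+y^2=s/(hr)$, this says that $t^2+y^2<2mt/d$. The semicircle in (i) has ends $0$ and $2m/d=t_0-\tau^2/t_0$, so the hole is of type (i). These arguments apply equally to $\gamma^*$.

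For the last assertion, put $p=t-t_0$. The semicircle has ends $t_0+\tau^2/(1-t_0)$ and $1$, so we need
$$(1-t)\bigl(p(1-t_0)-\tau^2\bigr)>y^2(1-t_0).$$
Since $\tau^2<p^2+y^2$, it is enough that $p(1-t)^2\ge y^2(2(1-t)+p)$. With $b=r-c\ge1$, this reads $p(hb^2-1)\ge2b/r$. It follows from (\ref{gap}), because $hb^2-1\ge(h-1)b$ and $t\ge1/r$.\epf

\hd{Proposition 2.6.}{\it If $(*)$ holds, or if $\rho>n^2$, then {\rm(C1)} and {\rm(C2)} hold.}

{\it Proof:} Assume first $(*)$. Then (C1) follows from Lemma 2.3. Suppose that a hole violates (C2). Since $(*)$ is also symmetric in $n$ and $m$, we may assume $t\le t_*$, that is, $rm\ge ck$. By $(*)$ we have $sn<ck$. So the hole is of type (i) and $t<t_0$, a contradiction.

Now assume $\rho>n^2$. By (\ref{viol}) we may suppose $m>n$. By (\ref{rho}) we have $2<\lambda\le\sqrt{h-1}$ and
$$\frac dk\ge1+\frac{h(\lambda-1)+1}{\lambda^2}\ge\frac h{\sqrt{h-1}}>3.6,$$
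the second expression being decreasing for $\lambda\ge2$. Put $\kappa_1=k(h+1)/(h-1)$. Then $\kappa_1\le13k/11<d/3\le\kappa$. Also $k(d-k)\ge(h-1)nm+nk$ and $2k\le(h-1)n$, so
$$\kappa_1(d-\kappa_1)=\frac{h+1}{h-1}\Bigl(k(d-k)-\frac{2k^2}{h-1}\Bigr)\ge(h+1)nm.$$
If a hole with $c>0$ outside $\gamma$ had $rm,sn\ge c\kappa_1$, we should get
$$nm(hc^2+1)=rm\cdot sn>c^2\kappa_1(d-\kappa_1)\ge c^2(h+1)nm,$$
which is impossible. So (C1) holds, even with $\kappa_1$ in place of $\kappa$.

Suppose that a hole $t+iy$ violates (C2). If $t\le t_*$, then $e=rm-ck\ge0$, and $m\le cn+e$ because $r\ge c+1$. The hole is of type (ii), so $rm<c\kappa_1$ and $sn-ck>c(d-\kappa_1-k)\ge n$. Now (\ref{id}) gives $c^2(\rho-1)<nm-en\le cn^2$, a contradiction.

If $t>t_*$, let $(r,s,c)$ be the integers of the reflected hole $1-t+iy$. This hole is of type (ii) for $\gamma^*$, so $rn<c\kappa_1$. Hence $e=k(t-t_*)=n-ck/r$ satisfies $0<e<2n/(h+1)$. Since $f(t)+y^2$ and $f_1(t)+y^2$ are positive, (\ref{sum}) gives
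$$\rho-1<he^2+k^2/r^2\le he^2+(n-e)^2<n^2,$$
again a contradiction.\epf

\hd{Lemma 2.7.}{\it If {\rm(C3)} fails, there is $k'>k$ such that $(n,d,k')$ satisfies {\rm(C3)} and $(*)$ and has Brill-Noether number at least $2$.}

{\it Proof:} We have $\mu(h-\mu)\ge2h$ for $2(h-4)/(h-8)\le\mu\le h-3$, as one checks at the two ends. So the failure of (C3) implies $\delta=h-\mu<3$, and then $\mu/(2h)\ge1/3$. Let $k'$ be the least integer for which (C3) holds. Then $\lambda'=k'/n\le\frac52-\frac\delta3$, and
$$\lambda'(\lambda'+\delta+1)\le\Bigl(\frac52-\frac\delta3\Bigr)\Bigl(\frac72+\frac{2\delta}3\Bigr)<10<h+1.$$
By (\ref{rho}), the new Brill-Noether number exceeds $1+n(k'-n)$. Now apply (\ref{viol}).\epf

\section{Two bundles on a K3 surface}

In this section we assume (C1). Consider the even lattice with basis $H,D,R$ and
$$H^2=2h,\quad H\cdot D=d,\quad D^2=2nm-2,\quad R^2=-2,\quad H\cdot R=0,\quad D\cdot R=1.$$
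For $B=cH+aD+bR$ we put $a(B)=a$, $Q(B)=a^2-ab+b^2$ and $q(B)=B^2+2Q(B)$. Then
\begin{equation}\label{q}
q(B)=2hc^2+2dca+2nma^2=\frac{(B\cdot H)^2}{2h}-a^2\ell^2,
\end{equation}
where $\ell^2=(d^2-4hnm)/(2h)>0$. So $H^\perp$ is negative definite, and its only $(-2)$-classes are $\pm R$.

An even lattice of signature $(1,2)$ is the Picard lattice of a projective K3 surface $S$ [Mo, Corollary 2.9]. After reflections and a change of sign, we may assume that $H$ is nef and $R$ is effective. Then $R$ is a smooth rational curve, and is the only irreducible curve orthogonal to $H$. A big and nef class on a K3 surface is base point free unless it has degree $1$ on some class $B$ with $B^2=0$ [SD]. For $H$ this would give $1/(2h)=a^2\ell^2+2Q(B)$, which is impossible. So the general member of $|H|$ is a non-singular curve of genus $g$, disjoint from $R$.

For a Mukai vector $w=(r,B,s)$ we put $a(w)=a(B)$ and $q(w)=q(B)-2rs$, and we write $q(w,w')$ for the associated bilinear form. This form is integral and has $R=(0,R,0)$ in its radical. We call $G=(r,cH,s)$ a {\it hole class} if $r>0$ and $rs=hc^2+1$; then $q(G,w)=\langle G,w\rangle$ for all $w$. The reason for introducing $q$ is that
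\begin{equation}\label{pos}
\mbox{if $w^2\ge-2$, then either $q(w)\ge0$ or $\pm w$ is a hole class.}
\end{equation}

Our main classes are
$$o=(1,0,1),\qquad v=(n,D,m),\qquad u=ko-v=(m,-D,n).$$
For $w=v$, $u$, $ve^{-H}$, $ue^H$ we have $w^2=-2$, $q(w)=0$ and $a(w)=\pm1$. We associate with these four classes the semicircles $\gamma_w$ given respectively by $\gamma$, the mirror image of $\gamma^*$ in the imaginary axis, $\gamma-1$ and $\gamma_1$. The centre of $\gamma_w$ is $t(w)=c_1(w)\cdot H/(2h\,\rk w)$. A hole class $G$ has $\chi(G,w)>0$ if and only if its hole is outside $\gamma_w$. Note also that $\chi(G,G')>0$ for any two hole classes.

\hd{3.1.}{\it Polarisations.} For real $x$, define the real class $\omega_x$ by
$$\omega_x\cdot H=1,\qquad\omega_x\cdot D=nx,\qquad\omega_x\cdot R=0.$$
Thus $\omega_{t_0}=H/(2h)$. Let $I=(t_0-\tau,t_0+\tau)$ be the interval on which $f<0$. The space $\omega_x^\perp$ is spanned by $R$ and $D-nxH$, and on it
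$$B^2=2hn^2a(B)^2f(x)-2Q(B).$$
For $x\in I$ this form is negative definite and its only $(-2)$-classes are $\pm R$. Hence every irreducible curve other than $R$ has positive degree for all $x\in I$, and $\omega_x$ is nef for $x\in\overline I$.

Write $\mu_x$ for the slope defined by $\omega_x$. A torsion-free sheaf is {\it $\mu_x$-stable} if every non-zero subsheaf of smaller rank has smaller slope; semistability is defined likewise. As for ample classes, stable sheaves are simple, and a semistable sheaf has a filtration whose {\it factors} are torsion-free and stable of the same slope. A non-zero map between stable sheaves of the same slope is generically an isomorphism. It is therefore unique up to a scalar, and for $x\in I$ the two first Chern classes agree modulo $R$.

The slopes of subsheaves of a fixed sheaf are bounded above at both ends of $\overline I$, so its walls are locally finite in $I$. Thus, as $x$ moves in $I$, a stable sheaf remains stable until it becomes strictly semistable. Finally, if $w,w'$ have ranks $r,r'>0$ and the same $\mu_x$-slope, expanding $q(r'c_1(w)-rc_1(w'))$ gives
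\begin{equation}\label{pair}
q(w,w')=\frac{r'}{2r}q(w)+\frac r{2r'}q(w')-\frac{hn^2\bigl(r'a(w)-ra(w')\bigr)^2}{rr'}f(x).
\end{equation}

\hd{Lemma 3.2.}{\it Let $x\in I$ and let $P$ be a $\mu_x$-semistable sheaf of class $w$.

{\rm(i)} If $w$ is a hole class, then $P$ is $\mu_x$-stable.

{\rm(ii)} If $q(w)=0$, $a(w)=\pm1$ and $P$ is not $\mu_x$-stable, then $P$ has a factor $P'$ whose class is a hole class $G$ with $\chi(G,w)>0$.

{\rm(iii)} If in {\rm(ii)} we also have $\Hom(P,P')=0$, then all factors but one have class $G$, and the class $w_0$ of the remaining factor has $q(w_0)=0$.}

{\it Proof:} Let $w_i$ be the classes of the factors, and suppose that there are at least two. A hole class is determined by its slope.

(i) No $w_i$ is a hole class, so (\ref{pos}) and (\ref{pair}) give $q(w_i,w)>-1$. These integers have sum $-2$, a contradiction.

(ii) If $w_i$ is not a hole class, then $q(w_i,w)>0$ by (\ref{pos}) and (\ref{pair}). There is such a $w_i$, since $a(w)\ne0$. As $\sum q(w_i,w)=0$, some $w_i$ is a hole class with $q(w_i,w)<0$.

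(iii) By Serre duality, $\dim\Hom(P',P)\ge e=\chi(G,w)$. So at least $e$ of the $w_i$ are congruent modulo $R$ to a class $G-(0,0,j_i)$, and $j_i\ge0$ because $q(w_i)\ge-2$. Let $e'\ge e$ be the number of $w_i$ of this form, let $j=\sum j_i$, and let $w_0$ be the sum of the others. Then $a(w_0)=\pm1$, so $\rk w_0>0$, and
$$q(w_0)=2e'(e-e')-2j\,\rk w_0\le0.$$
By (\ref{pos}) and (\ref{pair}), $q(w_i,w_{i'})\ge0$ for any summands $w_i,w_{i'}$ of $w_0$. Hence all these products vanish, $e'=e$ and $j=0$. By (\ref{pair}) the summands of $w_0$ have the same ratio $a/\rk$, so there is only one. The other factors have $q=-2$, and so have class $G$.\epf

\hd{Proposition 3.3.}{\it There exist $\mu_H$-stable vector bundles $F$ and $M$ on $S$ of classes $v$ and $u$.}

{\it Proof:} Let $w=v$ or $u$. For any ample class, a Mukai vector of positive rank and square at least $-2$ is the class of a semistable sheaf [Hu2, Chapter 10, Theorem 2.7]. The walls for $w$ are locally finite in the positive cone [HL, \S4.C]. Taking the ample ray close enough to that of $H$, we obtain a $\mu_H$-semistable sheaf $P$ of class $w$.

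By Lemma 2.5, no hole with real part $t(w)$ is outside $\gamma_w$. So $P$ is $\mu_H$-stable by Lemma 3.2(ii). Its double dual is also stable, and its class has square $-2-2\,\rk P\cdot{\rm length}(P^{**}/P)$. Hence $P$ is locally free.\epf

\section{A vanishing theorem}

We shall see in \S5 that $M$ is the kernel of the evaluation map of $F$. The next result is therefore the main step towards injectivity of the Petri map.

\hd{Theorem 4.1.}{\it Assume {\rm(C1)} and {\rm(C2)}, and assume $\gcd(n,d,k)=1$ if $\rho=1$. Then $\Hom(F,M(H))=0$.}

{\it Proof:} Interchanging $n$ and $m$ replaces $(F,M)$ by $(M^*,F^*)$ and does not change the statement. So we may assume $m\ge n$. Put $F_1=M(H)$; then $\mu_x(F)=x$ and $\mu_x(F_1)=1-nx/m$. By 3.1, we have the following.

\noindent$(\dagger)$\quad{\it If $x\in I$, $F$ and $P$ are $\mu_x$-stable, $a(P)\ne1$ and $\Hom(F,P)\ne0$, then $\mu_x(P)>x$.}

If $t_1\le t_0$, we apply this with $x=t_0$ and $P=F_1$. So assume $t_0<t_*<t_1$, and put
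$$J=\{x\in[t_0,t_1]\ |\ f(x)<0,\ f(x)\le f_1(x)\}.$$
As $f-f_1$ is increasing, $J$ is an interval. By (\ref{tstar}) it contains $[t_0,t_*)$, and it contains $t_*$ if $\rho\ge2$. A hole with real part in $J$ which was outside $\gamma$ would also be outside $\gamma_1$. So, by (C2) and Lemma 3.2(ii), $F$ is $\mu_x$-stable for all $x\in J$.

Now let $t+iy$ be a hole outside $\gamma_1$ with $t_0\le t\le t_1$, and let $G$ be its class. By (C2), $f(t)\le-y^2<f_1(t)$, so $t\in J$. By Lemma 3.2(i), a sheaf $P'$ of class $G$ which is $\mu_x$-stable for one $x\in I$ is so for all. Applying $(\dagger)$ with $x=t$, we obtain
\begin{equation}\label{FG}
\Hom(F,P')=0.
\end{equation}

{\it The case $\rho\ge2$.} Consider pairs $(P,x)$, with $x\in[t_0,t_*]$ and $P$ a $\mu_x$-stable sheaf of class $w$, such that
$$\Hom(F,P)\ne0,\qquad\mu_x(P)\le\mu_x(F_1),\qquad q(w)=0,$$
and $ue^H-w$ is a (possibly empty) sum of hole classes. If the theorem fails, $(F_1,t_0)$ is such a pair. Choose one with $\rk P$ minimal.

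Since $a(w)=-1$ and $\rk P\le m$, the slope of $P$ decreases at least as fast as that of $F_1$ when $x$ increases. So $\mu_{t_*}(P)\le t_*$, and $P$ is not $\mu_{t_*}$-stable by $(\dagger)$. Let $x'\in(x,t_*]$ be the first value at which $P$ is strictly semistable. Then $t_0\le x'\le\mu_{x'}(P)\le t_1$.

Let $P'$ and $G$ be as in Lemma 3.2(ii). We have $\chi(G,ue^H)\ge\chi(G,w)>0$, so (\ref{FG}) applies to every factor of class $G$. Just before $x'$, both $P$ and $P'$ are stable and $P$ has the greater slope, so $\Hom(P,P')=0$. By Lemma 3.2(iii) there is just one other factor $P_0$, and necessarily $\Hom(F,P_0)\ne0$. The pair $(P_0,x')$ contradicts minimality.

{\it The case $\rho=1$.} Here $f(t_*)=f_1(t_*)=0$ and $J=[t_0,t_*)$. For $x\in J$ the slope $\mu_x(F_1)$ lies in $(t_*,t_1]$, so it is not the real part of a hole outside $\gamma_1$. Thus $F_1$, like $F$, is stable on $J$, and both are $\mu_{t_*}$-semistable. By (C2), no hole has real part $t_*$.

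We claim that $F$ is $\mu_{t_*}$-stable. By (\ref{pos}) and (\ref{pair}), the classes $w_i$ of its factors satisfy $q(w_i)=q(w_i,v)=0$. One of them has $a(w_i)>0$, and then $a(w_i)=1$ because $w_i^2\ge-2$. Modulo $R$, we have $v-w_i=(r,cH,s)$ with $0\le r<n$, $c=rt_*$ and $rs=hc^2$. If $r>0$, this vector is a rational multiple of
$$(k,\ mH,\ hm^2/k)=(k,\ mH,\ hm-d+k).$$
The latter is primitive, since $\gcd(n,d,k)=1$. So $k$ divides $r$, which is impossible. Hence $r=0$, proving the claim. The same argument applies to $F_1$.

A non-zero map $F\to F_1$ would now force $n=m$. Then $2d=(h+4)n$ by (\ref{rho}), and $\gcd(n,d,k)=1$ implies that $h$ is odd. But in that case there is a hole with real part $\frac12=t_*$, a contradiction.\epf

\section{Sections and restriction}

In this section we assume (C1) and (C3). Our object is to prove the following.

\hd{Proposition 5.1.}{\it {\rm(i)} We have $h^0(F)=k$ and $H^1(M)=H^1(F(-H))=0$, and there is an exact sequence}
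\begin{equation}\label{ev}
0\to M\to H^0(F)\otimes\co_S\to F\to0.
\end{equation}
{\it {\rm(ii)} The restriction of $F$ to a non-singular curve $X\in|H|$ is stable.}

\hd{5.2.}{\it Stability conditions.} We use the following facts from [Br, \S\S5--9 and Proposition 11.2]. Let $\beta,\omega$ be real divisor classes with $\omega$ ample, and put $Z(w)=\langle e^{\beta+i\omega},w\rangle$. Suppose that $Z(w)\notin\RR_{\le0}$ whenever $\rk w>0$ and $w^2=-2$. Then $Z$ is the central charge of a stability condition on $D^b(S)$, which varies continuously with $(\beta,\omega)$. Its heart contains the torsion sheaves, the $\mu_\omega$-stable sheaves of slope $>\beta\cdot\omega$, and the shifts $P[1]$ of those of slope $\le\beta\cdot\omega$.

The semistable objects of a given phase form an abelian category of finite length. Its simple objects are the stable ones, and their classes satisfy $w^2\ge-2$. For a fixed object, stability is an open condition and semistability a closed one. Finally, if $P$ is a $\mu_\omega$-stable bundle of slope $\beta\cdot\omega$, then $P[1]$ is stable of phase $1$ [Hu1, Theorem 0.2].

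Since $H$ is not ample, we have to perturb it. For $z=t+iy$ in the upper half-plane and small $\epsilon\ge0$, take
$$\beta+i\omega=zH-\epsilon\zeta R,\qquad\zeta=h+i,$$
and write $Z_{z,\epsilon}$ for the central charge. Then $Z_{z,\epsilon}(R)=2\epsilon\zeta$, and $Z_z=Z_{z,0}$ is given by
$$Z_z(r,B,s)=z\,B\cdot H-s-hrz^2.$$
The kernel of $Z_{z,\epsilon}$ is negative definite. So, for $z$ in a compact set and $\epsilon$ small, the classes with $w^2\ge-2$ and $|Z_{z,\epsilon}(w)|$ below a given bound lie in one finite set. We refer to this as {\it finiteness}.

Let $\Lambda$ be the real space of vectors $(r,cH,s)$, which has signature $(2,1)$, and let $\bar w$ be the orthogonal projection of $w$ to $\Lambda$. Then $Z_z(w)=Z_z(\bar w)$ and, by (\ref{q}),
\begin{equation}\label{bar}
\bar w^2=q(w)+a(w)^2\ell^2.
\end{equation}
The kernel of $Z_z$ on $\Lambda$ is spanned by $(1,tH,h|z|^2)$. This identifies the upper half-plane with the hyperbolic plane of negative lines in $\Lambda$. A hole class spans the line of its hole, and $\gamma_w$ is the geodesic $\bar w^\perp$. By (\ref{pos}) and (\ref{bar}), a non-zero class with $w^2\ge-2$ and $Z_z(w)=0$ is, up to sign, either $R$ or the class of a hole at $z$.

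Let $U$ be the set of points which are neither holes nor vertically below a hole. On a compact subset of $U$, we obtain stability conditions $\sigma_{z,\epsilon}$ for all small $\epsilon>0$. Indeed, if $w=(r,B,s)$ has $r>0$, $w^2=-2$ and $Z_{z,\epsilon}(w)\in\RR_{\le0}$, the Hodge index theorem gives
$$Z_{z,\epsilon}(w)=\frac{-2+r^2\omega^2-(B-r\beta)^2}{2r}\ge-1.$$
If this happened for arbitrarily small $\epsilon$, finiteness would give such a $w$ and a point $z\in U$ with $Z_z(w)\in\RR_{\le0}$. Then $t=B\cdot H/(2hr)$ and $\bar w^2\le-2hr^2y^2$. So $w$ would be the class of a hole at or above $z$, a contradiction.

\bigskip
For the rest of the section, $w$ denotes one of $v$, $u$, $ve^{-H}$, so that $\bar w^2=\ell^2$. We say that a hole {\it shades} $z$ (for $w$) if it lies on the open geodesic segment which joins $z$ perpendicularly to $\gamma_w$.

\hd{Lemma 5.3.}{\it Let $z_j\to z\in U$ and $\epsilon_j\to0$, and let $P_j$ be strictly $\sigma_{z_j,\epsilon_j}$-semistable of class $w$. Then one of the following holds.

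{\rm(i)} For infinitely many $j$, $P_j$ has a stable factor whose class is, up to sign, that of a hole which shades $z$.

{\rm(ii)} $Z_z(w)$ is a positive multiple of $-\langle w,R\rangle\zeta$.}

{\it Proof:} By finiteness, we may assume that the set of classes $w_i$ of stable factors does not depend on $j$. Let $\Pi\subset\Lambda$ be the plane on which $Z_z/Z_z(w)$ is real. It has signature $(1,1)$, and its negative lines form the geodesic through $z$ perpendicular to $\gamma_w$. Each $w_i\ne\pm R$ has $\bar w_i\in\Pi$ and $Z_z(w_i)/Z_z(w)>0$.

The linear forms $Z_z/Z_z(w)$ and $\langle\,\cdot\,,\bar w\rangle$ on $\Pi$ vanish at $z$ and at the foot of the perpendicular respectively. Both are positive on the closed half of the positive cone which contains $\bar w$ (apart from $0$). They have opposite signs exactly on the segment between these two points. So, if (i) fails, $\langle\bar w_i,\bar w\rangle\ge0$ whenever $\pm w_i$ is a hole class. Any other $w_i\ne\pm R$ has $\bar w_i^2\ge a(w_i)^2\ell^2$ by (\ref{pos}) and (\ref{bar}). For these, the reversed Cauchy-Schwarz inequality gives
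$$\langle\bar w_i,\bar w\rangle\ge|a(w_i)|\,\ell^2.$$

The sum of $\langle\bar w_i,\bar w\rangle$ over all the factors is $\ell^2$, and some factor has $a(w_i)\ne0$. For this factor equality holds, so $\bar w_i=\bar w$. All the other factors therefore have $Z_z=0$. Having equal phases, they have the same class $R'=\pm R$. If there are $e\ge1$ of them, then $(w-eR')^2\ge-2$ forces $\langle w,R'\rangle=-1$, that is, $R'=-\langle w,R\rangle R$. As $Z_{z_j,\epsilon_j}(w)$ is a positive multiple of $Z_{z_j,\epsilon_j}(R')$, (ii) follows.\epf

\bigskip
{\it Proof of Proposition 5.1:} Let $p_0=i/\sqrt h$, the hole of class $o$. Fix a large $y_1$ and a small $\delta>0$. Let $\Gamma_w$ be the path which runs horizontally from $t(w)+iy_1$ to $iy_1$, and then down to $p_0+i\delta$. Let $A$ be the arc
$$p_0+\delta e^{i\theta},\qquad\pi/2\le\theta\le\theta_1<3\pi/2.$$
The numbers $Z_{p_0}(v)$, $-Z_{p_0}(u)$ and $-Z_{p_0}(ve^{-H})$ lie in the open upper half-plane. We choose $\theta_1$, before $\delta$, so that $\theta_1-\pi/2$ exceeds their arguments. The holes other than the integer translates of $p_0$ have height at most $1/(2\sqrt h)$, so $\Gamma_w\cup A\subset U$.

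{\it Step 1: shading.} Let $z$ lie on $\Gamma_w$ or on its continuation down to $p_0$. Then $z$ is outside $\gamma_w$, it is outside the semicircle orthogonal to $\gamma_w$ which ends at $0$, and its real part lies between $0$ and $t(w)$. Distinct geodesics orthogonal to $\gamma_w$ are disjoint, so these three properties persist along the perpendicular from $z$ until it reaches $\gamma_w$. By Lemma 2.5, the only hole with these properties is $p_0$. (For $w=ve^{-H}$, translate by $1$ and use the last assertion of the lemma.)

As holes are discrete, it follows that, for small $\delta$, no hole other than $p_0$ shades a point of $\Gamma_w\cup A$. The points shaded by $p_0$ lie strictly on the opposite side of the imaginary axis from $t(w)$. Since $t(u)$ and $t(ve^{-H})$ are negative, a point of $\Gamma_w\cup A$ can be shaded only when $w=v$, and it then lies on $A$ and has $t<0$.

{\it Step 2: case {\rm(ii)} of Lemma 5.3 does not occur on $\Gamma_w\cup A$.} If $\tau_w$ is the radius of $\gamma_w$, then
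$$Z_z(w)=h\,\rk w\,\bigl(\tau_w^2-(z-t(w))^2\bigr).$$
For $w=v$ we have $\langle w,R\rangle=1$ and ${\rm Im}\,Z_z(w)\ge0$ on the path. For $w=u$ we have $\langle w,R\rangle=-1$ and ${\rm Im}\,Z_z(w)\le0$. For $w=ve^{-H}$, either $Z_z(w)$ is real or
$$\frac{{\rm Re}\,Z_z(w)}{{\rm Im}\,Z_z(w)}\le\frac{t-t(w)}{2y}<\sqrt h<h.$$
In each case (ii) is excluded.

{\it Step 3: stable objects.} Let $\epsilon>0$ be small. The bundles $F$, $M$ and $F(-H)$ are $\mu_H$-stable, hence also slope stable for $y_1H-\epsilon R$. By 5.2, each is $\sigma_{z,\epsilon}$-stable at a point $z$ of height $y_1$ which tends to the initial point of $\Gamma_w$ as $\epsilon\to0$. By Lemma 5.3 and Steps 1 and 2, for small $\epsilon$ the object $F$ is stable along $\Gamma_v$, while $M[1]$ and $F(-H)[1]$ are stable along their paths $\Gamma_w$ and along $A$.

Similarly $\co_S$ is stable of phase $0$ at a point close to the top of $A$. It stays stable along $A$. Indeed, $|Z_{z,\epsilon}(o)|$ is small there. So, for $\delta$ and $\epsilon$ small, finiteness shows that every stable factor has $Z_{p_0}=0$, and hence has class $\pm o$ or $\pm R$. Opposite classes cannot both occur, so there is only one factor. Since $Z_z(o)=-h(z-p_0)(z+p_0)$, the phase of $\co_S$ along $A$ is close to $(\theta-\pi/2)/\pi$.

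{\it Step 4: proof of {\rm(i)}.} At the end of $A$, the phase of $\co_S$ exceeds those of $M[1]$ and $F(-H)[1]$. This gives $H^1(M)=H^1(F(-H))=0$. By slope stability $H^2(F)=0$, so $h^0(F)\ge\chi(F)=k$. Hence $F$ is not stable at the end of $A$.

Consider the first point of $A$ at which $F$ is strictly semistable. By Lemma 5.3 and Steps 1 and 2, we can choose $\epsilon$ so that $F$ and $\co_S$ have the same phase there. Now $\co_S$ is a simple object in the category of semistable objects of this phase. So, for $V\subset H^0(F)$ of dimension $k$, the map $V\otimes\co_S\to F$ is injective in that category. Its cokernel $N$ has the same class $-u$, and the same phase, as the stable object $M[1]$. Since $\chi(N,M[1])=2$, Serre duality gives a non-zero map between them in one direction or the other, and this must be an isomorphism. We obtain an exact sequence $0\to M\to V\otimes\co_S\to F\to0$, and $V=H^0(F)$ because $H^1(M)=0$.

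{\it Step 5: proof of {\rm(ii)}.} On the imaginary axis,
$$Z_{iy}(v)=nhy^2-m+idy,\qquad-Z_{iy}(ve^{-H})=m-d+nh-nhy^2+i(2hn-d)y.$$
The arguments of these two numbers cross when
$$hy^2=\lambda-1+\mu(h-\mu)/(2h).$$
By (C3), this happens in the interior of the vertical part of our paths, for $\delta$ small and $y_1$ large. So, for small $\epsilon$, there is a point at which $F$ and $F(-H)[1]$ are stable of the same phase. There the torsion sheaf $E=F|_X$ is semistable, with these two objects as its stable factors.

A proper subbundle $E'\subset E$ with $\mu(E')\ge\mu(E)$ would be a subobject of $E$ in the heart, with phase at least that of $E$. It would therefore be semistable of the same phase, and so be isomorphic to one of the two factors. This is impossible, as it has rank $0$ on $S$.\epf

\section{Non-emptiness and the Petri map}

We can now assemble the results of \S\S3--5.

\hd{Theorem 6.1.}{\it Assume {\rm(C1)}, {\rm(C2)} and {\rm(C3)}, and assume $\gcd(n,d,k)=1$ if $\rho=1$. Let $X\in|H|$ be non-singular. Then $E=F|_X$ is stable of rank $n$ and degree $d$, $h^0(E)=k$, and the Petri map of $E$ is injective.}

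{\it Proof:} By Proposition 5.1, $E$ is stable and $H^0(E)=H^0(F)$ has dimension $k$. Restrict (\ref{ev}) to $X$ and tensor with $E^*\otimes K=F^*(H)|_X$. This identifies the kernel of the Petri map with $H^0(F^*\otimes M(H)|_X)$. Let $\xi$ be the equation of $X$. By Theorem 4.1, there is an exact sequence
$$0\to H^0(F^*\otimes M(H)|_X)\to\Ext^1(F,M)\stackrel{\xi}{\longrightarrow}\Ext^1(F,M(H)).$$
Since $M$ is simple and $H^1(M)=0$, the space $\Ext^1(F,M)$ is spanned by the class $\eta$ of (\ref{ev}). It remains to prove that $\xi\eta\ne0$.

The section $\xi$ vanishes nowhere on $R$. So, if $\xi\eta=0$, the restriction of (\ref{ev}) to $R$ splits. Then $F|_R$ is a direct summand of a trivial bundle, whereas it has degree $D\cdot R=1$. This contradiction completes the proof.\epf

\hd{Theorem 6.2.}{\it Theorems {\rm A}, $\tilde{\rm A}$ and {\rm B} hold.}

{\it Proof:} Suppose that the hypotheses of Theorem A hold, or that $\rho>n^2$. By Lemmas 2.7 and 1.3, we may increase $k$ if necessary and assume (C3). Proposition 2.6 gives (C1) and (C2). Theorem 6.1 and Lemma 1.3 now give the conclusions of Theorems A and $\tilde{\rm A}$.

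If $\rho>(n-1)(m-1)$, then $(*)$ holds by (\ref{viol}). In this case $\rho=1$ is possible only for $m=1$, when $\gcd(n,k)=1$. So Theorem A applies, and this completes Theorem B.

For Theorem $\tilde{\rm A}$ there remains the case $\rho=1$, $j=\gcd(n,d,k)>1$. The triple $(n/j,d/j,k/j)$ again has Brill-Noether number $1$ and satisfies $(*)$. Every curve carries a semistable bundle with these invariants, by the above if $n/j\ge2$ and by the classical existence theorem [ACGH] if $n=j$. We take the direct sum of $j$ copies.\epf

\section{The case $n=2$}

In rank $2$ the triples which violate $(*)$ can be treated directly.

\hd{Theorem 7.1.}{\it Theorem {\rm C} holds.}

{\it Proof:} By (\ref{rho}), $\mu\ge\lambda+h(1-1/\lambda)\ge\frac32+\frac h3>4$. So we are in the range (\ref{range}), and by Theorems A and $\tilde{\rm A}$ we may assume that some $(r,s,c)$ violates $(*)$. Then $c=1$ and $k\ge4$ by (\ref{viol}). Since $2\le\lambda\le\sqrt h$,
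$$d/k\ge1+h(\lambda-1)/\lambda^2\ge\sqrt h>3.$$
So (\ref{both}) fails, and either $2s=k$ or $r(k-2)=k$. In the second case $k=4$ and $r=2$, and we can interchange $r$ and $s$. Thus we may assume $k=2s$, where $rs=g$ and $r,s\ge2$.

Put $d_0=h+s-r$. The failure of $(*)$ says that $d<2d_0+2$. The triple $(2,2d_0,k)$ has Brill-Noether number $-3$, so $d=2d_0+1$. The triple $(1,d_0,s)$ has Brill-Noether number $0$. By Castelnuovo's count [ACGH, Chapter V], a generic curve carries at least two line bundles $A_1\not\cong A_2$ of degree $d_0$ with $s$ sections. Take a point $p$ and an elementary transformation
$$0\to A_1\oplus A_2\to E\to\co_p\to0$$
in which $E$ is locally free and $A_1$, $A_2$ remain subbundles. A line subbundle of $E$ of degree greater than $d_0$ would meet $A_1\oplus A_2$ in a subsheaf of degree at least $d_0$. This subsheaf would be $A_1$ or $A_2$, which is impossible since these are subbundles. So $E$ is stable of degree $d$ with $h^0(E)\ge k$. The assertion for every curve follows by specialisation, as in Lemma 1.3.\epf

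\end{document}
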